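# Stochastic Homogenisation of the Generalised Parabolic Anderson Model with Correlated Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove stochastic homogenisation of the g-PAM equation on the two-dimensional torus when the coefficient field oscillates at scale $\varepsilon$ and is correlated with the noise. The medium has finite range of dependence, and the coefficient field may be non-symmetric and merely measurable. If the noise is regularised at scale $\delta$, the renormalised solutions converge to the solution of a constant coefficient g-PAM equation with an additional nonlinear transport term. This term is given by a cell formula that depends on $\lim\delta/\varepsilon$, and in general homogenisation and renormalisation do not commute. We also solve the equation for every deterministic, bounded measurable, uniformly elliptic coefficient field, and prove quenched homogenisation for all stationary ergodic fields independent of the noise.

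## 1 Introduction

Let $a$ be a stationary, uniformly elliptic random matrix field on $\mathbb R^2$, and let $V$ be a centred stationary potential built from the same randomness. We study the limit $\varepsilon\to0$ of the generalised parabolic Anderson model (g-PAM)

$$
\partial_tu-\nabla\cdot a(x/\varepsilon)\nabla u=\sum_{i,j=1}^2f_{ij}(u)\,\partial_iu\,\partial_ju+g(u)\,\varepsilon^{-1}V(x/\varepsilon)\qquad\text{on }(0,\infty)\times\mathbb T^2. \tag{1.1}
$$

The rescaled potential is, or converges to, a spatial white noise, so (1.1) has to be renormalised. We show that the renormalised solutions converge. The correlation between $a$ and $V$ survives in the limit as a transport term $\nabla\cdot\Psi(u)$ that is absent from (1.1).

The constant coefficient equation was solved in [GIP, Hai], and an invariance principle for its linear version was proved in [CGP]. Regular deterministic coefficients are treated in [Sin, BSS]. For periodic coefficients, homogenisation was established in [CX, HS1] for $\phi^4_2$, by Chen, Fehrman and Xu [CFX] for g-PAM with $f=0$, and by Hairer and Singh [HS2] for $\Phi^4_3$ and for g-PAM with gradient terms. Both works on g-PAM use expansions of the Green's function of a regular periodic operator. They find that, with suitable counterterms, homogenisation and renormalisation commute. The random case is raised as an open problem in [CFX].

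Clozeau and Singh [CS] constructed solutions at fixed $\varepsilon$ for coefficients correlated with the noise, as a preliminary step towards stochastic homogenisation. We carry out that programme for g-PAM, using the divergence form of the homogenisation works above. We know of no earlier homogenisation theorem for the nonlinear g-PAM equation with random coefficients, or for a singular SPDE whose coefficients are correlated with its noise.

Two classical results are close in spirit. In dimension one, where no renormalisation is needed, the linear analogue of (1.1) was homogenised by Iftimie, Pardoux and Piatnitski [IPP]. For periodic media, Allaire and Piatnitski [AP] found that a large reaction term can generate nonlinear convection. In their setting the cell problem for the potential is solvable and the limit is a deterministic PDE. Here that cell problem has in general no solution of finite energy, and the limit is a singular SPDE.

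### 1.1 Solution theory based on Meyers' estimate

As in other pathwise theories, the argument has two parts.

1. We construct a finite list of renormalised functions of the coefficient field and the noise, called the model.
2. We show that the solution depends continuously on the model.

Our models take values in Banach spaces that do not depend on the coefficient field, so homogenisation becomes convergence of models. No Schauder estimate is used. Instead we use that in two dimensions each dyadic piece of white noise has size of order one in $W^{-1,p}$. By Meyers' estimate [Mey], $1-\nabla\cdot a\nabla$ can be inverted on this space for some $p>2$. An arbitrarily small algebraic gain therefore suffices to sum the pieces.

Fix $\lambda\in(0,1)$. A matrix $a$ is called *elliptic* if $e\cdot ae\ge\lambda|e|^2$ and $e\cdot a^{-1}e\ge\lambda|e|^2$ for all $e\in\mathbb R^2$.

**Assumption 1.1** (the medium). Let $\omega=(\omega_z)_{z\in\mathbb Z^2}$ be i.i.d. with values in a standard Borel space. The measurable elliptic field $a$ and the distribution $V$ on $\mathbb R^2$ are measurable functions of $\omega$ with the following properties.

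- (i) Shifting $\omega$ by $z\in\mathbb Z^2$ translates $(a,V)$ by $z$.
- (ii) For some $r_0$, the restriction of $(a,V)$ to any open set $U$ depends only on the $\omega_z$ with $\operatorname{dist}(z,U)\le r_0$.
- (iii) For $\varphi\in C_c^\infty$, one has $\mathbb EV(\varphi)=0$ and $\|V(\varphi)\|_{L^4(\Omega)}\lesssim\|\varphi\|_{L^2}$.

Nothing further is assumed about the joint law of $a$ and $V$. We single out two cases.

- **(F)** $V$ is a function and $\sup_x\mathbb E|V(x)|^4<\infty$. The bound in (iii) then follows from (ii). Examples are random checkerboards and Poisson inclusions which determine both $a$ and $V$.
- **(G)** $V$ is a white noise and $a=A(\sigma*V)$. Here $\sigma\in C_c^\infty(\mathbb R^2)$, and $A$ is a smooth map into the elliptic matrices with bounded derivatives. This is the correlation structure of [CS].

For $\varepsilon=1/N$ with $N$ a large integer, let $\omega^N$ be the periodic extension of $(\omega_z)_{z\in[0,N)^2}$. On $\mathbb T^2$ we set

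$$
a_\varepsilon=a(\cdot/\varepsilon,\omega^N),\qquad \zeta_\varepsilon=\varepsilon^{-1}V(\cdot/\varepsilon,\omega^N).
$$

Fix $\psi\in C_c^\infty$ whose integer translates sum to one, and put $\psi_z=\psi((\cdot-z)/\varepsilon)$ for $z\in\varepsilon\mathbb Z^2/\mathbb Z^2$. For smooth $\varphi$, (iii) gives $\zeta_\varepsilon(\varphi)=\sum_z\varphi(z)\zeta_\varepsilon(\psi_z)+O(\varepsilon)$ in $L^4(\Omega)$. By the central limit theorem for finitely dependent variables, $\zeta_\varepsilon$ converges in law in $H^{-2}(\mathbb T^2)$ to $\varsigma\xi$, where $\xi$ is a white noise and

$$
\varsigma^2=\sum_{z\in\mathbb Z^2}\mathbb E\big[V(\psi)\,V(\psi(\cdot-z))\big].
$$

Using Skorokhod's theorem, we couple the media for different $\varepsilon$ so that this convergence holds in probability. In case (G) one can simply take $\zeta_\varepsilon=\xi$ and $a_\varepsilon=A(h_\varepsilon)$ with $h_\varepsilon=\varepsilon^{-1}\sigma(\cdot/\varepsilon)*\xi$.

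### 1.2 Main results

Throughout, $f_{ij}$ and $g$ are smooth, $g'$ is bounded, and the initial condition $u_0$ is Lipschitz. We fix an even $\rho\in C_c^\infty(B_1)$ of integral one, and write $\rho^\delta=\delta^{-2}\rho(\cdot/\delta)$ and $\zeta^\delta=\rho^\delta*\zeta$.

We first introduce a class of equations that contains both (1.1) and its limits. Let $I=\{0\}\cup\{1,2\}^2$, and set $g_0=g'$ and $g_{ij}=f_{ij}g$. A *pair* $(a,b)$ consists of a measurable elliptic field $a$ on $\mathbb T^2$ and measurable symmetric matrix fields $(b^\mu)_{\mu\in I}$ with $|b^\mu|\le\lambda^{-2}$, where $b^0=a_s$ is the symmetric part of $a$. We write $b(a)$ for the choice with $\nabla u\cdot b^{ij}\nabla u=\partial_iu\,\partial_ju$. Given also vectors $\gamma^\mu\in\mathbb R^2$ and functions $\zeta$ and $c^\mu$, consider

$$
\partial_tu-\nabla\cdot a\nabla u=\sum_{i,j}f_{ij}(u)\,\nabla u\cdot b^{ij}\nabla u+g(u)\zeta+\sum_{\mu\in I}g_\mu(u)\big(2\gamma^\mu\cdot\nabla u-c^\mu g(u)\big),\qquad u(0)=u_0. \tag{1.2}
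$$

We call $(a,b,\gamma,\zeta,c)$ the data of (1.2). For $b=b(a)$ and $\gamma=0$, this is g-PAM with its usual counterterms. The terms containing $\gamma$ equal $\nabla\cdot\Psi_\gamma(u)$, where $\Psi_\gamma'=2\sum_\mu g_\mu\gamma^\mu$.

Solutions are maximal, with lifetime $T_*\in(0,\infty]$; see Proposition 2.3. We write $u_n\to u$ if $\liminf T_*(u_n)\ge T_*(u)$ and the convergence is uniform on $[0,T]\times\mathbb T^2$ for every $T<T_*(u)$. Convergence in probability means that every subsequence has a further subsequence along which this holds almost surely.

For a pair $(a,b)$, define

$$
R_a=(1-\nabla\cdot a\nabla)^{-1},\qquad Q^\mu(w,w')=\nabla R_aw\cdot b^\mu\nabla R_aw',\qquad c^\mu_\delta[a,b]=\mathbb E\,Q^\mu(\xi^\delta,\xi^\delta). \tag{1.3}
$$

The expectation is over a white noise, with $(a,b)$ held fixed. For $\mu=0$ this is the Wick counterterm of [CFX], up to the mass in $R_a$.

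For a stationary field on $\mathbb R^2$, write $\langle F\rangle=\mathbb E\int_{[0,1]^2}F$. Given a stationary square integrable vector field $G$, let $\nabla\chi[G]$ be the unique stationary square integrable gradient field with $\langle\nabla\chi\rangle=0$ and $\nabla\cdot(a\nabla\chi+G)=0$. The corrector matrix and the homogenised pair are

$$
Pe=e+\nabla\chi[ae],\qquad \bar a=\langle aP\rangle,\qquad \bar b^\mu=\langle P^{\mathsf T}b^\mu(a)P\rangle. \tag{1.4}
$$

The first theorem constructs the limiting objects and treats coefficients that are independent of the noise.

**Theorem 1.2.** *Let $\varsigma\ge0$ and $\gamma$ be fixed.*

*(i) For every deterministic pair $(a,b)$, the solutions of (1.2) with data $(a,b,\gamma,\varsigma\xi^\delta,\varsigma^2c_\delta[a,b])$ converge in probability as $\delta\to0$. The limit, denoted by $u[a,b,\gamma,\varsigma\xi]$, does not depend on $\rho$.*

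*(ii) Let $(a_n,b_n)$ be deterministic pairs such that $R_{a_n}w\to R_aw$ and $Q_n(w,w')\to Q(w,w')$ as distributions for all smooth $w,w'$. For any $\delta_n\to0$, with $\delta_n=0$ allowed, the solutions in (i) for $(a_n,b_n)$ and $\delta_n$ converge in probability to $u[a,b,\gamma,\varsigma\xi]$.*

*(iii) Let $a$ be any stationary ergodic elliptic field independent of $\xi$, and let $a_n$ be the restriction of $a(\cdot/\varepsilon_n)$ to $[0,1)^2$, where $\varepsilon_n\to0$. For almost every realisation of $a$, part (ii) applies to $(a_n,b(a_n))$ with limit $(\bar a,\bar b)$.*

If $f=0$, only $\mu=0$ matters, and by the div-curl lemma (ii) applies to every H-convergent sequence. For constant $a$, with $b=b(a)$ and $\gamma=0$, the counterterms in (i) are constants and the limit is the usual solution of g-PAM.

To describe the effect of correlations, set

$$
k_{\ell,\ell'}(x)=x\int_\ell^{\ell'}\rho^s(x)\,\frac{ds}s,\qquad\text{so that}\qquad\nabla\cdot k_{\ell,\ell'}=\rho^\ell-\rho^{\ell'}. \tag{1.5}
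$$

For $0<\tau<\tau'<\infty$, define

$$
\gamma^\mu(\tau,\tau')=\big\langle P^{\mathsf T}b^\mu(a)\,\nabla\chi[k_{\tau,\tau'}*V]\big\rangle,\qquad\gamma(\tau)=\lim_{\tau'\to\infty}\gamma(\tau,\tau'). \tag{1.6}
$$

We also put $\gamma(\infty)=0$ and $\gamma(0)=\lim_{\tau\to0}\gamma(\tau)$.

Let $Q_\varepsilon$ be the form (1.3) of the pair $(a_\varepsilon,b(a_\varepsilon))$. Our counterterms are the deterministic constants

$$
c^\mu_{\varepsilon,\delta}=C^\mu_{\varepsilon,\delta}:=\mathbb E\int_{\mathbb T^2}Q^\mu_\varepsilon(\zeta_\varepsilon^\delta,\zeta_\varepsilon^\delta),
$$

except in case (G), where we add a local random function:

$$
c^\mu_{\varepsilon,\delta}=C^\mu_{\varepsilon,\delta}+\log_+(\varepsilon/\delta)\big(\mathfrak c^\mu(a_\varepsilon)-\mathbb E\mathfrak c^\mu(a_\varepsilon)\big),\qquad
\mathfrak c^\mu(a)=\frac{\operatorname{tr}(b^\mu(a)a_s^{-1})}{4\pi\sqrt{\det a_s}}. \tag{1.7}
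$$

Let $u_{\varepsilon,\delta}$ solve (1.2) with data $(a_\varepsilon,b(a_\varepsilon),0,\zeta_\varepsilon^\delta,c_{\varepsilon,\delta})$. This is the renormalised form of (1.1), and the following is our main result.

**Theorem 1.3.** *Under Assumption 1.1, the limit $\gamma(\tau)$ exists for every $\tau>0$. If $\varepsilon,\delta\to0$ and $\delta/\varepsilon\to\tau\in(0,\infty]$, then*

$$
u_{\varepsilon,\delta}\to u[\bar a,\bar b,\gamma(\tau),\varsigma\xi]\qquad\text{in probability.}
$$

*In cases (F) and (G), $\gamma(0)$ exists and the same conclusion holds for $\tau=0$. In these cases all the following limits exist in probability:*

$$
\lim_{\varepsilon\to0}\lim_{\delta\to0}u_{\varepsilon,\delta}=u[\bar a,\bar b,\gamma(0),\varsigma\xi],\qquad
\lim_{\delta\to0}\lim_{\varepsilon\to0}u_{\varepsilon,\delta}=u[\bar a,\bar b,0,\varsigma\xi]. \tag{1.8}
$$

In case (F), the inner limit $\delta\to0$ is the weak solution with the unregularised potential $\zeta_\varepsilon$. The next proposition, proved in Section 5, shows that the two limits in (1.8) can differ.

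**Proposition 1.4** (non-commutation).

*(i) If $\nabla\cdot\Psi_\gamma(u_0)\not\equiv0$, then almost surely $u[\bar a,\bar b,\gamma,\varsigma\xi]\ne u[\bar a,\bar b,0,\varsigma\xi]$. This remains true if arbitrary constants are added to the counterterms of either equation.*

*(ii) In case (G), let $A(h)=\mathrm{Id}+t\sin(h)B$, where $B$ is a matrix with $|B|\le1$. As $t\downarrow0$,*

$$
\gamma^0(0)=\tfrac t2(B-B^{\mathsf T})y+O(t^2|\log t|),\qquad\gamma^{11}(0)+\gamma^{22}(0)=-tB^{\mathsf T}y+O(t^2|\log t|),
$$

*where $y=-\frac1{2\pi}e^{-\|\sigma\|_{L^2}^2/2}\int\sigma(x)\,x|x|^{-2}\,dx$.*

**Remark 1.5.** One has $y\neq0$ if, for example, $\sigma\ge0$ is non-zero and supported in $\{x_1>0\}$. Thus even the linear PAM can acquire a drift when $a$ is not symmetric. For scalar $a$, with $f_{ij}=\delta_{ij}$ and $g(u)=u$, the limit contains the Burgers term $(\gamma^{11}+\gamma^{22})\cdot\nabla(u^2)$.

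**Remark 1.6.** In case (G) and for fixed $\varepsilon$, the function $c_{\varepsilon,\delta}-|\log\delta|\,\mathfrak c(a_\varepsilon)$ converges as $\delta\to0$, by (4.5) below. The divergent part is therefore the random function found in [CS], where deterministic counterterms were shown to fail. In the homogenisation limit they do suffice as long as $\delta\ge\varepsilon^K$ for some fixed $K$; see Step 1 in the proof of Proposition 4.1.

Several ingredients come from earlier work. The change of variables in Section 2 is that of Doss and Sussmann [Dos, Sus], and for $g(u)=u$ it is the transform of Hairer and Labbé [HL]. Including a random operator in the model is familiar from dispersive equations [GKO]. The combination of a variance inequality with Meyers' estimate goes back to Naddaf and Spencer [NS]; see also [GO]. The main new step is the treatment of the random operator. Its fluctuations are summable over scales, while its mean is concentrated at scale $\varepsilon$ and converges to the transport term.

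**Scope for generalisation and outlook.** We do not treat time-dependent coefficients, the $\phi^{K+1}_2$-equation, or the non-divergence form operators of [CS], and we give no rate in $\varepsilon$. Convergence holds up to the lifetime of the limit, which is infinite for the linear PAM. More singular equations would need more than the small gain that Meyers' estimate provides.

### 1.3 Notations

We write $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, $e_k(x)=e^{2\pi ik\cdot x}$, and $\|\cdot\|_r$ for the norm of $L^r(\mathbb T^2)$. Pairings of complex functions are bilinear. The index $\mu$ is often omitted.

Let $Du=(u,\nabla u)$ and $D^*(G_0,G')=G_0-\nabla\cdot G'$, so that $W^{-1,p}=D^*L^p$. With $\mathbf a=\operatorname{diag}(1,a)$, we set

$$
\mathcal L_a=D^*\mathbf aD=R_a^{-1},\qquad S_a=DR_aD^*.
$$

The transpose of $S_a$ is $S_{a^{\mathsf T}}$. Implicit constants never depend on $\varepsilon$, $\delta$, dyadic levels or Fourier modes. The exponent $\theta\in(0,1]$ depends only on $\lambda$ and may decrease from line to line.

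## 2 Solution theory

### 2.1 Function spaces and models

The next lemma is due to Meyers [Mey] and Gröger and Rehberg [GR]. We prove the uniform version that we need in Appendix A.

**Lemma 2.1.** *There is $p\in(2,4)$, depending only on $\lambda$, such that the following holds uniformly over elliptic fields $a$.*

*(i) $S_a$ is bounded on $L^r$ for $p'\le r\le p$, where $p'=p/(p-1)$.*

*(ii) $K_t=e^{-t\mathcal L_a}$ is a strongly continuous analytic semigroup on $W^{-1,p}$, and its generator has domain $W^{1,p}$. Put $B^{\pm1}=W^{\pm1,p}$, and $B^s=B^s_{p,p}$ for $|s|<1$. For $t\le1$, $s,s'\in[-1,1]$ and integers $j\ge0$,*

$$
\|\mathcal L_a^jK_t\|_{B^s\to B^{s'}}\lesssim t^{-j-(s'-s)/2}\qquad\text{provided that }j\ge1\text{ or }s\le s'.
$$

Subtracting the equations for two coefficient fields gives

$$
S_{a'}G'-S_aG=S_{a'}\big(G'-G-(\mathbf a'-\mathbf a)S_aG\big). \tag{2.1}
$$

Set $\nu=1-2/p$ and $\kappa=\nu/10$, and define

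$$
\mathcal X=B^{1-\kappa}_{p,p},\qquad\mathcal W=B^{-1+\kappa}_{p,p},\qquad\mathcal Z=B^{-\kappa}_{p/2,p},\qquad\mathcal Y=L(\mathcal W,\mathcal Z).
$$

The Besov embedding and multiplication theorems [BCD, Chapter 2] give

$$
\mathcal X\subset C^{9\kappa}\subset L^{p/2}\subset\mathcal Z\subset B^{-1+9\kappa}\subset\mathcal W,\qquad C^{9\kappa}\cdot\mathcal Z\subset\mathcal Z,\qquad\nabla\mathcal X\subset\mathcal Z. \tag{2.2}
$$

Let $\Lambda$ be a $j$-linear map, $j\in\{0,1,2\}$, with arguments in $\mathcal W$ and values in $\mathcal X$ or $\mathcal Z$. For $j=0$ this is just an element of $\mathcal X$ or $\mathcal Z$. We write $\|\Lambda\|$ for its norm. We write $\|\Lambda\|_*$ for the stronger norm obtained on replacing $\mathcal W,\mathcal X,\mathcal Z$ by $W^{-1,p},W^{1,p},L^{p/2}$ respectively. By Lemma 2.1, the $\mathcal X$-valued map $R_a$ and the $\mathcal Z$-valued map $Q$ satisfy $\|R_a\|_*+\|Q\|_*\lesssim1$. The *Fourier coefficients* of $\Lambda$ are

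$$
\hat\Lambda(k_0,\dots,k_j)=\int e_{k_0}\,\Lambda(e_{k_1},\dots,e_{k_j}).
$$

**Lemma 2.2.** *For $N\ge1$,*

$$
\|\Lambda\|\lesssim N^{-\kappa}\|\Lambda\|_*+N^3\sum_{|k_0|,\dots,|k_j|\le2N}|\hat\Lambda(k_0,\dots,k_j)|. \tag{2.3}
$$

*In particular:*

*(i) If $\|\Lambda_n\|_*$ is bounded and every Fourier coefficient tends to zero, then $\|\Lambda_n\|\to0$.*

*(ii) Suppose that $\Lambda$ is random, $\mathbb E\|\Lambda\|_*^2\lesssim1$, and all Fourier coefficients are $O(\alpha)$ in $L^2(\Omega)$ for some $\alpha\le1$. Then $\mathbb E\|\Lambda\|^2\lesssim\alpha^{\kappa/5}$.*

*Proof.* Let $\pi_N$ be a smooth Fourier cut-off that equals one on $|k|\le N$ and vanishes on $|k|\ge2N$. It is uniformly bounded on all six spaces. Moreover, $1-\pi_N$ has norm $O(N^{-\kappa})$ as a map $W^{1,p}\to\mathcal X$, $L^{p/2}\to\mathcal Z$ and $\mathcal W\to W^{-1,p}$.

Applying $\pi_N$ to the value and to each argument of $\Lambda$ therefore costs the first term in (2.3). What remains is a sum of $O(N^6)$ rank one maps, each of norm at most $CN^3$ times the modulus of a Fourier coefficient. This gives (2.3) and (i). For (ii), take $N=\alpha^{-1/10}$. ∎

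A *model* is a tuple $M=(a,Q,X,Y,Z)$. Here $a$ is an elliptic field, each $Q^\mu\colon\mathcal W^2\to\mathcal Z$ is a bounded bilinear map, $X\in\mathcal X$, $Y^\mu\in\mathcal Y$ and $Z^\mu\in\mathcal Z$. The distance $d(M,M')$ is the sum of the norms $\|\cdot\|$ of the differences of $R_a,Q,X,Y$ and $Z$.

For data with $\zeta\in L^p$ and $c\in L^{p/2}$, the *canonical model* $M(a,b,\gamma,\zeta,c)$ has $Q$ as in (1.3) and

$$
X=R_a\zeta,\qquad Yw=Q(\zeta,w)+\gamma\cdot\nabla R_aw,\qquad Z=Q(\zeta,\zeta)+2\gamma\cdot\nabla X-c. \tag{2.4}
$$

By the proof of Lemma 2.2, canonical models and their limits form a separable space. No measurability issue therefore arises below.

### 2.2 Solutions to the g-PAM equation

**Proposition 2.3.** *To each model $M$ one can associate a lifetime $T_*>0$ and a function $u\in C([0,T_*)\times\mathbb T^2)$ such that the following holds.*

*(i) For a canonical model, $u$ is the unique maximal weak solution of (1.2) in $C([0,T_*),W^{1,p})$.*

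*(ii) If $d(M_n,M)\to0$, then $u_n\to u$.*

*Proof.* *Step 1. Change of variables.* Let $\Phi(x,y)$ solve $\partial_x\Phi=g(\Phi)$ with $\Phi(0,y)=y$. For a canonical model, write

$$
u=\Phi(X,v),\qquad v=\Phi(-X,u),\qquad J=\partial_y\Phi(X,v)>0.
$$

Since $p>2$, the space $W^{1,p}$ is stable under smooth compositions and its elements multiply $W^{-1,p}$. Hence $u$ belongs to $C([0,T],W^{1,p})\cap C^1([0,T],W^{-1,p})$ if and only if $v$ does. Every weak solution in $C([0,T],W^{1,p})$ is of this class.

We have $\partial_tu=J\partial_tv$ and $\nabla u=g\nabla X+J\nabla v$, and therefore

$$
\nabla\cdot a\nabla u=g\,(X-\zeta)+J\,\nabla\cdot a\nabla v+gg'\,\nabla X\cdot a_s\nabla X+2g'J\,\nabla X\cdot a_s\nabla v+\partial_y^2\Phi\,\nabla v\cdot a_s\nabla v .
$$

Here and below, $g$, $g_\mu$ and $f_{ij}$ are evaluated at $\Phi(X,v)$. The term $g\zeta$ cancels in (1.2). That equation is thus equivalent to $\partial_tv+\mathcal L_av=\mathcal N(v,\mathcal L_av)$ with $v(0)=v_0:=\Phi(-X,u_0)$, where

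$$
\mathcal N(v,w)=v+\frac{gX}J+\sum_{\mu\in I}\Big(\frac{g_\mu g}J\,Z^\mu+2g_\mu\,Y^\mu w+H_\mu\,Q^\mu(w,w)\Big), \tag{2.5}
$$

with $H_0=\partial_y^2\Phi/J$ and $H_{ij}=f_{ij}J$.

*Step 2. Fixed point.* All scalar coefficients in (2.5) are smooth functions of $(X,v)$. By (2.2), for an arbitrary model, $\mathcal N$ maps $\mathcal X\times\mathcal W$ into $\mathcal Z$. Moreover, $v_0\in\mathcal X$ depends continuously on $X$. Lemma 2.1 and (2.2) give

$$
\begin{aligned}
\|K_t\|_{\mathcal X\to\mathcal X}&\lesssim1,&\qquad\|\mathcal L_aK_t\|_{\mathcal X\to\mathcal W}&\lesssim t^{-\kappa},\\
\|K_t\|_{\mathcal Z\to\mathcal X}&\lesssim t^{-1+5\kappa},&\|\mathcal L_aK_t\|_{\mathcal Z\to\mathcal W}&\lesssim t^{-1+4\kappa}.
\end{aligned} \tag{2.6}
$$

For $T\le1$, let $E_T$ consist of the $(v,w)\in C([0,T],\mathcal X)\times C((0,T],\mathcal W)$ with finite norm $\sup_t(\|v(t)\|_{\mathcal X}+t^{2\kappa}\|w(t)\|_{\mathcal W})$. Define

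$$
\Gamma(v,w)=(\tilde v,\mathcal L_a\tilde v),\qquad\tilde v(t)=K_tv_0+\int_0^tK_{t-s}\,\mathcal N(v(s),w(s))\,ds.
$$

On a ball of $E_T$, we have $\|\mathcal N(v(t),w(t))\|_{\mathcal Z}\lesssim t^{-4\kappa}$, together with the corresponding Lipschitz bound. By (2.6), the integral contributes $O(T^\kappa)$ both to the norm of $\Gamma$ and to its Lipschitz constant. So $\Gamma$ is a $\frac12$-contraction of a ball, for a time $T$ that depends only on $\|v_0\|_{\mathcal X}$ and the norms of $Q,X,Y,Z$.

Iterating gives a unique maximal solution $v$, whose $\mathcal X$-norm blows up at $T_*$ if $T_*<\infty$. We set $u=\Phi(X,v)$. For the linear PAM, $\mathcal N$ is linear, so $T_*=\infty$.

For a canonical model, $v_0\in W^{1,p}$. Since $\|K_t\|_{\mathcal Z\to W^{1,p}}\lesssim t^{-1+9\kappa/2}$, the solution $v$ is continuous in $W^{1,p}$ on $[0,T_*)$. By Step 1, $u$ solves (1.2). Conversely, a weak solution satisfies Duhamel's formula with $\mathcal N\in C([0,T],L^{p/2})$, and so yields a fixed point of $\Gamma$ in $E_T$. This proves (i).

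*Step 3. Continuity.* Let $M_n\to M$. Then $R_{a_n}\to R_a$ as operators on $L^2$, so $K^n_t\to K_t$ strongly on $L^2$ by the Trotter–Kato theorem.

Fix $t_0>0$. By Lemma 2.1, $K_t^n$ and its first two time derivatives are bounded from $W^{-1,p}$ to $W^{1,p}$, uniformly in $n$ and $t\in[t_0,1]$. Hence the Fourier coefficients of $K_t^n$ and of $\mathcal L_{a_n}K_t^n=-\partial_tK^n_t$ converge uniformly on $[t_0,1]$. By (2.3), both operators converge in $L(\mathcal W,\mathcal X)$, uniformly on $[t_0,1]$.

Since $t_0$ is arbitrary, the differences of these operators satisfy the last three bounds in (2.6) with an additional factor $o(1)t^{-\kappa}$. We also have $\sup_{t\le1}\|(K^n_t-K_t)v_0\|_{\mathcal X}\to0$. For $v_0\in W^{1,p}$ this follows from $\|K^n_tv_0-v_0\|_{\mathcal X}\lesssim t^{\kappa/2}\|v_0\|_{W^{1,p}}$, and the general case follows by density.

These bounds show that $\Gamma_n(v,w)\to\Gamma(v,w)$ in $E_T$ for fixed $(v,w)$. The maps $\Gamma_n$ are uniform contractions of a common ball, so their fixed points converge. Finitely many iterations cover any interval $[0,T]$ with $T<T_*$. ∎

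For a regular noise, convergence of models is elementary.

**Lemma 2.4.** *Let $(a_n,b_n)$ be random pairs. Assume that the Fourier coefficients of $R_{a_n}$ and $Q_n$ converge in probability to those of a deterministic pair $(a,b)$. Let $\zeta_n\to\zeta$ in probability in $L^p$, with $\sup_n\mathbb E\|\zeta_n\|_p^4<\infty$. Then, in probability,*

$$
M\big(a_n,b_n,\gamma,\zeta_n,\mathbb EQ_n(\zeta_n,\zeta_n)\big)\to M\big(a,b,\gamma,\zeta,\mathbb EQ(\zeta,\zeta)\big).
$$

*Proof.* By (2.3), $R_{a_n}\to R_a$ and $Q_n\to Q$ in norm, in probability. Since $L^p\subset\mathcal W$, each random term in (2.4) converges. The expectations converge because $Q_n(\zeta_n,\zeta_n)$ is bounded in $L^2(\Omega,\mathcal Z)$. ∎

### 2.3 Proof of Theorems 1.2 and 1.3

By Proposition 2.3, it is enough to prove that the models converge in probability. For Theorem 1.2(i) this is Proposition 3.1, and for Theorem 1.3 it is Proposition 4.1. The existence of $\gamma(\tau)$ is part of Lemma 4.3.

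For Theorem 1.2(ii), let $M^n_\delta$ and $M_\delta$ be the models of Proposition 3.1 for $(a_n,b_n)$ and $(a,b)$. For fixed $\ell>0$,

$$
d(M^n_{\delta_n},M_0)\le d(M^n_{\delta_n},M^n_\ell)+d(M^n_\ell,M_\ell)+d(M_\ell,M_0).
$$

The middle term tends to zero in probability by Lemma 2.4. The other two have expectation $O(\ell^\theta+\delta_n^\theta)$, uniformly in $n$. Letting $n\to\infty$ and then $\ell\to0$ proves (ii). Part (iii) follows from Lemma B.1. ∎

## 3 Stochastic estimates for measurable coefficients

This section constructs the model for a deterministic pair.

**Proposition 3.1.** *Let $(a,b)$ be deterministic and $M_\delta=M(a,b,\gamma,\varsigma\xi^\delta,\varsigma^2c_\delta[a,b])$. There is a random model $M_0$, independent of the choice of $\rho$, such that $\mathbb E\,d(M_\delta,M_0)\lesssim\delta^\theta$ uniformly in $(a,b)$.*

We prove the underlying bounds in a setting that also covers Section 4. Let $(\omega_z)$ be independent variables indexed by $\varepsilon\mathbb Z^2/\mathbb Z^2$. A random field or distribution on $\mathbb T^2$ is called *$r$-local* if its restriction to any open set $U$ depends only on the $\omega_z$ with $\operatorname{dist}(z,U)\le r$. We assume that a pair $(a,b)$ and a distribution $\zeta$ are $C\varepsilon$-local, and that

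$$
\mathbb E\zeta(\varphi)=0,\qquad\|\zeta(\varphi)\|_{L^4(\Omega)}\lesssim\|\varphi\|_2. \tag{3.1}
$$

This holds for $(a_\varepsilon,b(a_\varepsilon),\zeta_\varepsilon)$. Indeed, if the support of $\varphi$ has diameter at most $1/2$, then (3.1) is a rescaling of Assumption 1.1(iii). A fixed partition of unity gives the general case. The assumptions also hold, with every $\varepsilon$, for a deterministic pair and a white noise.

A *block of level $n\ge0$* is a function $\eta_n=D^*G_n$ with $G_n=\mathbf k_n*\zeta$, where $\mathbf k_n\in C_c^\infty(\mathbb R^2,\mathbb R^3)$ satisfies

$$
|\mathbf k_n(x)|+2^{-n}|\nabla\mathbf k_n(x)|\lesssim2^n\,\mathbf 1_{|x|\le2^{1-n}}.
$$

By (3.1),

$$
\sup_x\|G_n(x)\|_{L^4(\Omega)}\lesssim1,\qquad\sup_x\|\eta_n(x)\|_{L^4(\Omega)}\lesssim2^n. \tag{3.2}
$$

By (1.5), $\zeta^\ell-\zeta^{\ell'}$ is a block of level $n$ whenever $2^{-n}\le\ell\le\ell'\le2^{1-n}$. For $0<\delta\le1$ we thus have the finite decomposition

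$$
\zeta^\delta=\sum_{n\ge0}\eta_n,\qquad\eta_0=\zeta^1,\qquad\eta_n=\zeta^{2^{-n}\vee\delta}-\zeta^{2^{1-n}\vee\delta}\quad(n\ge1). \tag{3.3}
$$

For arbitrary blocks $\eta_n,\eta_m$, which may differ even when $m=n$, set

$$
X_n=R_a\eta_n,\qquad Y_n=Q(\eta_n,\cdot),\qquad\bar Y_n=\mathbb EY_n,\qquad Z_{nm}=Q(\eta_n,\eta_m)-\mathbb EQ(\eta_n,\eta_m).
$$

Since $p<4$, the $\|\cdot\|_*$-norms of all four are $O(1)$ in $L^2(\Omega)$.

**Lemma 3.2.** *Let $m\le n$ and $r_n=2^{-n}\vee\varepsilon$. Then*

$$
\mathbb E\|X_n-\mathbb EX_n\|^2+\mathbb E\|Y_n-\bar Y_n\|^2\lesssim r_n^\theta,\qquad
\mathbb E\|\bar Y_n\eta_m\|\lesssim2^{-\theta m},\qquad
\mathbb E\|Z_{nm}-\bar Y_n\eta_m\|\lesssim r_n^\theta.
$$

*Proof of Proposition 3.1.* By (2.2) and (2.4), we may assume $\gamma=0$. Take $\zeta=\varsigma\xi$. Since $(a,b)$ is deterministic, $\mathbb EX_n=0$ and $\bar Y_n=0$. Applying Lemma 3.2 with $\varepsilon\le2^{-n}$ gives

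$$
\mathbb E\|X_n\|^2+\mathbb E\|Y_n\|^2+\mathbb E\|Z_{nm}\|\lesssim2^{-\theta n}\qquad(m\le n). \tag{3.4}
$$

The last three components of $M_\delta$ are $\sum X_n$, $\sum Y_n$ and $\sum Z_{nm}$ for the blocks (3.3). Hence $\mathbb E\,d(M_\delta,M_\ell)\lesssim\ell^\theta$ for dyadic $\ell\ge\delta$, which gives the convergence.

If $\tilde\rho$ is another mollifier, then $\tilde\rho-\rho$ is the divergence of a field in $C_c^\infty(B_1)$. For $\delta=2^{-n}$, changing the mollifier therefore adds one block of level $n$. By (3.4), the limit is unchanged. ∎

Lemma 3.2 rests on the following variance bound.

**Lemma 3.3.** *Let $r\ge\varepsilon$. Suppose that the elliptic field $a$, a complex $3\times3$ matrix field $\mathbf b$, and vector fields $G_1,G_2$ are $r$-local. Assume that $|\mathbf b|\lesssim1$ and $\sup_x\|G_i(x)\|_{L^4(\Omega)}\lesssim1$. Then*

$$
F=\int S_aG_1\cdot\mathbf b\,S_aG_2\qquad\text{satisfies}\qquad\|F-\mathbb EF\|_{L^2(\Omega)}\lesssim r^\nu. \tag{3.5}
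$$

*Proof.* Since $\|F\|_{L^2(\Omega)}\lesssim1$, we may assume $r\le1/2$. Partition the grid into rectangles $B$ with sides comparable to $r$. A superscript $B$ means that the variables in $B$ have been resampled independently. Resampling changes $a$, $\mathbf b$ and $G_i$ only on a neighbourhood $\tilde B$ of $B$. These neighbourhoods have area $O(r^2)$ and bounded overlap. Put

$$
U_i=S_aG_i,\qquad \tilde G_i=|G_i|+\sum_B\mathbf 1_{\tilde B}|G_i^B|,\qquad H_i=\tilde G_i+|U_i|.
$$

Bounded overlap gives $\mathbb E\|\tilde G_i\|_p^4\lesssim1$. Also $|G_i^B|\le\tilde G_i$ everywhere, so that $\|U_i^B\|_p+\|H_i\|_p\lesssim\|\tilde G_i\|_p$.

We use (2.1), the boundedness of $S_{a^B}$ on $L^{p'}$, and Hölder's inequality with $1/p'-1/2=\nu/2$. This gives

$$
\|U_i^B-U_i\|_{p'}+\|\mathbf 1_{\tilde B}U_i\|_{p'}\lesssim\|\mathbf 1_{\tilde B}H_i\|_{p'}\lesssim r^\nu\|\mathbf 1_{\tilde B}H_i\|_2.
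$$

Now

$$
F^B-F=\int(U_1^B-U_1)\cdot\mathbf b^BU_2^B+U_1\cdot(\mathbf b^B-\mathbf b)U_2^B+U_1\cdot\mathbf b\,(U_2^B-U_2),
$$

and hence

$$
|F^B-F|\lesssim r^\nu\big(\|\mathbf 1_{\tilde B}H_1\|_2\|\tilde G_2\|_p+\|\tilde G_1\|_p\|\mathbf 1_{\tilde B}H_2\|_2\big).
$$

Summing the squares, we get $\sum_B|F^B-F|^2\lesssim r^{2\nu}\|\tilde G_1\|_p^2\|\tilde G_2\|_p^2$. The Efron–Stein inequality $\mathbb E|F-\mathbb EF|^2\le\frac12\sum_B\mathbb E|F^B-F|^2$ concludes the proof. ∎

*Proof of Lemma 3.2.* Each Fourier coefficient of $Q(\eta_n,\eta_m)$, $Y_n$ and $X_n$ has the form (3.5) with $G_1=G_n$:

- for $Q(\eta_n,\eta_m)$, take $\mathbf b=e_k\operatorname{diag}(0,b^\mu)$ and $G_2=G_m$;
- for $Y_n$, take the same $\mathbf b$ and $G_2=(e_l,0,0)$;
- for $X_n$, take $\mathbf b=\operatorname{diag}(e_k,0,0)$ and $G_2=(1,0,0)$, using $R_a1=1$.

The field $G_n$ is $Cr_n$-local. Lemmas 3.3 and 2.2(ii) therefore give the first claim, as well as $\mathbb E\|Z_{nm}\|\lesssim r_m^\theta$.

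For the second claim, write $\int e_k\,\bar Y_n\eta_m=\int\bar W\cdot G_m$. Here $\bar W=\mathbb E[S_{a^{\mathsf T}}\mathbf bS_aG_n]$, with $\mathbf b=e_k\operatorname{diag}(0,b^\mu)$, is deterministic and bounded in $L^2$. By (3.1) and Young's inequality, the $L^4(\Omega)$-norm of this integral is at most $C\|\mathbf k_m\|_{L^1}\lesssim2^{-m}$. Since $\|\bar Y_n\eta_m\|_*\lesssim\|G_m\|_p$, Lemma 2.2(ii) applies.

So far we have $\mathbb E\|Z_{nm}-\bar Y_n\eta_m\|\lesssim2^{-\theta m}+\varepsilon^\theta$. On the other hand, $\mathbb E\eta_m=0$, so

$$
Z_{nm}-\bar Y_n\eta_m=(Y_n-\bar Y_n)\eta_m-\mathbb E\big[(Y_n-\bar Y_n)\eta_m\big].
$$

By the first claim and (3.2), the expected norm of this expression is $O(r_n^\theta2^m)$. We combine the two bounds using

$$
\min(2^{-\theta m},\alpha2^m)\le\alpha^{\theta/2}\qquad(0<\alpha\le1), \tag{3.6}
$$

which follows by comparing $2^m$ with $\alpha^{-1/2}$. This gives the third claim. ∎

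## 4 Stochastic estimates for correlated coefficients

We now work under Assumption 1.1 and use the notation of Section 3 with $(a,b,\zeta)=(a_\varepsilon,b(a_\varepsilon),\zeta_\varepsilon)$. Let $M_{\varepsilon,\delta}$ be the canonical model of $u_{\varepsilon,\delta}$. Let $\bar M^\gamma_\delta$, $\delta\ge0$, be the models of Proposition 3.1 for $(\bar a,\bar b)$ and $\gamma$.

**Proposition 4.1.** *The following limits hold in probability.*

*(i) For fixed $\delta>0$, $M_{\varepsilon,\delta}\to\bar M^0_\delta$ as $\varepsilon\to0$.*

*(ii) In cases (F) and (G), $M_{\varepsilon,\delta}$ has a limit $M_{\varepsilon,0}$ as $\delta\to0$.*

*(iii) If $\varepsilon,\delta\to0$ and $\delta/\varepsilon\to\tau\in(0,\infty]$, then $M_{\varepsilon,\delta}\to\bar M_0^{\gamma(\tau)}$. In cases (F) and (G), $\tau=0$ and $\delta=0$ are also allowed.*

The proof uses three lemmas, which are established afterwards. The first says that $\bar Y_n$ is small unless $2^{-n}$ is comparable to $\varepsilon$. Put

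$$
q_n=\min\big(2^n\varepsilon,(2^n\varepsilon)^{-1}\big),\qquad\bar Y^\delta=\mathbb EQ(\zeta^\delta,\cdot).
$$

**Lemma 4.2.** *One has $\|\bar Y_n\|\lesssim q_n^\theta$ if $2^n\varepsilon\le1$. In cases (F) and (G), this holds for all $n$.*

**Lemma 4.3.** *Let $\tau\in(0,\infty]$, or $\tau\in[0,\infty]$ in cases (F) and (G). Then $\gamma(\tau)$ exists. If $\varepsilon\to0$ and $\delta\in(0,1]$ satisfies $\delta/\varepsilon\to\tau$, then $\bar Y^\delta\to\gamma(\tau)\cdot\nabla R_{\bar a}$ in $\mathcal Y$.*

**Lemma 4.4.** *In cases (F) and (G), $\mathbb E\,d(M_{\varepsilon,\delta},M_{\varepsilon,\delta'})\lesssim\varepsilon^{-16}(\delta')^\theta$ for $0<\delta\le\delta'\le\varepsilon$.*

*Proof of Proposition 4.1.* Lemma 4.4 gives (ii). When $\tau=0$, it also allows us to replace $\delta$ by $\delta\vee\varepsilon^K$ for a large fixed $K\ge2$. We may therefore assume $\delta\ge\varepsilon^K$ in all cases. Then only $O(|\log\varepsilon|)$ blocks in (3.3) are non-zero.

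*Step 1. The counterterm.* Let $M^\delta$ be the canonical model obtained from $M_{\varepsilon,\delta}$ on replacing $c_{\varepsilon,\delta}$ by the function $\mathbb EQ(\zeta^\delta,\zeta^\delta)$. We claim that $\mathbb E\,d(M_{\varepsilon,\delta},M^\delta)\to0$.

An $\varepsilon$-periodic function $\Lambda$ with zero integral has no Fourier modes with $|k|<1/\varepsilon$. By (2.3), it satisfies $\|\Lambda\|\lesssim\varepsilon^\kappa\|\Lambda\|_*$. By stationarity this applies to $\mathbb EQ(\zeta^\delta,\zeta^\delta)-C_{\varepsilon,\delta}$, whose $\|\cdot\|_*$-norm is $O(|\log\varepsilon|^2)$.

In case (G), the field $\mathfrak c(a_\varepsilon)-\mathbb E\mathfrak c(a_\varepsilon)$ is bounded, centred and $C\varepsilon$-local. Its Fourier coefficients are therefore $O(\varepsilon)$ in $L^2(\Omega)$. By Lemma 2.2(ii), the random part of (1.7) has expected $\mathcal Z$-norm $O(\varepsilon^\theta|\log\varepsilon|)$. This proves the claim.

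The periodicity argument also gives $\|\mathbb EX_n\|\lesssim\varepsilon^\kappa$, because $\int X_n=\int\eta_n$ is centred.

*Step 2. Fixed regularisation.* By Lemma B.1, the Fourier coefficients of $R_{a_\varepsilon}$ and $Q_\varepsilon$ converge in probability to those of $(\bar a,\bar b)$. The limits are deterministic, so this does not depend on how the media are coupled. Lemma 2.4 then gives $M^\ell\to\bar M^0_\ell$ for fixed $\ell>0$. Together with Step 1, this proves (i).

*Step 3. The small scales.* Fix $\ell=2^{-n_0}$ and let $\delta<\ell$. With the blocks (3.3), put

$$
\Theta=\bar Y^\delta-\bar Y^\ell=\sum_{n>n_0}\bar Y_n.
$$

Let $\tilde M^\ell$ be obtained from $M^\ell$ by adding $\Theta$ to its $Y$-component and $2\Theta\zeta^\ell$ to its $Z$-component. The differences between the $X$-, $Y$- and $Z$-components of $M^\delta$ and $\tilde M^\ell$ are, respectively,

$$
\sum_{n>n_0}X_n,\qquad\sum_{n>n_0}(Y_n-\bar Y_n),
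$$

and

$$
\sum_{n>n_0}\sum_{m\le n}(2-\mathbf 1_{m=n})(Z_{nm}-\bar Y_n\eta_m)+\sum_{n_0<m\le n}(2-\mathbf 1_{m=n})\,\bar Y_n\eta_m. \tag{4.1}
$$

By Lemma 3.2 and Step 1, all these sums except the last have expected norm $O(\ell^\theta+\varepsilon^\theta)$.

For the last sum, we note that $\|\bar Y_n\|\lesssim q_n^\theta$ for every block that occurs. If $\tau=0$ or $2^n\varepsilon\le1$, this is Lemma 4.2. If $\tau>0$, then $\delta\gtrsim\varepsilon$ with a constant depending on $\tau$. The remaining levels then have $q_n\gtrsim1$, and the bound $\|\bar Y_n\|\lesssim1$ suffices.

Using (3.2), Lemma 3.2 and (3.6), we obtain

$$
\mathbb E\|\bar Y_n\eta_m\|\lesssim\min(2^{-\theta m},q_n^\theta2^m)\le2^{-\theta m/2}\,q_n^{\theta^2/4}.
$$

Any positive power of $q_n$ is summable in $n$, uniformly in $\varepsilon$. The last sum in (4.1) therefore has expected norm $O(\ell^\theta)$, and

$$
\mathbb E\,d(M^\delta,\tilde M^\ell)\lesssim\ell^\theta+\varepsilon^\theta. \tag{4.2}
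$$

*Step 4. Conclusion.* Since $\ell/\varepsilon\to\infty$, Lemma 4.3 gives $\Theta\to\gamma(\tau)\cdot\nabla R_{\bar a}$. By Step 2 and (2.4), it follows that $\tilde M^\ell\to\bar M_\ell^{\gamma(\tau)}$ in probability. Letting $\ell\to0$ and using (4.2) and Proposition 3.1 proves (iii). ∎

### 4.1 Stochastic estimates away from the correlation scale

In case (G), the high frequencies of the noise are almost independent of the coefficient field. Let $c_{nm}[a]$ denote the expectation of $Q(\eta_n,\eta_m)$ over an independent white noise, with the pair $(a,b(a))$ held fixed.

**Lemma 4.5.** *In case (G), let $m\le n$ and $2^m\varepsilon\ge1$. Then*

$$
\mathbb E\|X_n\|^2+\mathbb E\|Y_n\|^2+\mathbb E\big\|Q(\eta_n,\eta_m)-c_{nm}[a_\varepsilon]\big\|\lesssim q_m^\theta.
$$

*Proof.* Write $\zeta_\varepsilon=\xi$ and $a_\varepsilon=A(h_\varepsilon)$. Let $\Pi$ be the projection onto the Fourier modes $|k|\le L:=(2^m/\varepsilon)^{1/2}$, and let $\xi'$ be an independent white noise. Set

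$$
a^\circ=A(\Pi h_\varepsilon),\qquad\xi^\circ=\Pi\xi'+(1-\Pi)\xi.
$$

Then $\xi^\circ$ is a white noise independent of $a^\circ$. We mark with $\circ$ the objects built from $(a^\circ,b(a^\circ),\xi^\circ)$. For $j\ge m$,

$$
\mathbb E|(1-\Pi)h_\varepsilon(x)|^2\le L^{-2}\,\mathbb E|\nabla h_\varepsilon(x)|^2\lesssim(L\varepsilon)^{-2}=q_m,\qquad
\mathbb E|G_j(x)-G_j^\circ(x)|^2\lesssim L^2\|\mathbf k_j\|_{L^1}^2\lesssim q_m.
$$

These variables are Gaussian and $A$ is Lipschitz. Hence $a_\varepsilon(x)-a^\circ(x)$ and $G_j(x)-G_j^\circ(x)$ are $O(q_m^{1/2})$ in every $L^r(\Omega)$ with $r<\infty$.

Let $F$ be a Fourier coefficient of $X_n$, $Y_n$ or $Q(\eta_n,\eta_m)$, written in the form (3.5). By (2.1) and Hölder's inequality with $1/2=\nu/2+1/p$,

$$
|F-F^\circ|\lesssim\Big(\|a_\varepsilon-a^\circ\|_{2/\nu}+\sum_{i=1}^2\|G_i-G_i^\circ\|_2\Big)\Big(1+\sum_{i=1}^2\big(\|G_i\|_p+\|G_i^\circ\|_p\big)\Big)^2.
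$$

Thus $F-F^\circ=O(q_m^{1/2})$ in $L^2(\Omega)$. Using one independent noise in both terms and averaging over it gives the same bound for the Fourier coefficients of $c_{nm}[a_\varepsilon]-c_{nm}[a^\circ]$.

By Lemma 2.2(ii), we may replace all objects in the statement by their $\circ$-versions at a cost $O(q_m^\theta)$. To those we apply (3.4) conditionally on $a^\circ$, and use $2^{-n}\le q_m$. ∎

*Proof of Lemma 4.2.* First let $2^n\varepsilon\ge1$. In case (G), apply Lemma 4.5 with $m=n$. In case (F), $\|G_n(x)\|_{L^4(\Omega)}\lesssim\varepsilon^{-1}\|\mathbf k_n\|_{L^1}\lesssim q_n$, so $\|\bar Y_n\|_*\lesssim q_n$.

Now let $2^n\varepsilon\le1$. A Fourier coefficient of $\bar Y_n$ equals $\mathbb E\int G_n\cdot W$, where

$$
W=S_{a^{\mathsf T}}(\mathbf bU),\qquad U=S_a(e_l,0,0),\qquad\mathbf b=e_k\operatorname{diag}(0,b^\mu).
$$

We have the deterministic bound $\|U\|_2+\|W\|_2\lesssim1$.

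Decompose $G_n=\sum_zG_{n,z}$ with $G_{n,z}=\mathbf k_n*(\psi_z\zeta)$, where $z$ runs over the $\varepsilon^{-2}$ grid points. The field $G_{n,z}$ is centred and supported in a ball of radius $C2^{-n}$. By (3.1), its values are $O(2^n\varepsilon)$ in $L^4(\Omega)$. Consequently,

$$
\sum_z\mathbb E\|G_{n,z}\|_p^2\lesssim\varepsilon^{-2}(2^n\varepsilon)^2\,2^{-4n/p}=2^{2\nu n}.
$$

The field $G_{n,z}$ depends only on the variables within distance $C\varepsilon$ of $z$. Let $U^z$ and $W^z$ be obtained by resampling these variables. Then $W^z$ is independent of $G_{n,z}$, so $\mathbb E\int G_{n,z}\cdot W^z=0$.

Resampling changes $a$ and $\mathbf b$ only on a ball $B_z$ of radius $C'\varepsilon$ around $z$. Applying (2.1) first to $U$ and then to $W$ gives

$$
\|W^z-W\|_{p'}\lesssim\big\|\mathbf 1_{B_z}(|U|+|W|)\big\|_{p'}\lesssim\varepsilon^\nu\big\|\mathbf 1_{B_z}(|U|+|W|)\big\|_2.
$$

The balls have bounded overlap, so $\sum_z\|W^z-W\|_{p'}^2\lesssim\varepsilon^{2\nu}$. By the Hölder and Cauchy–Schwarz inequalities,

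$$
\Big|\mathbb E\int G_n\cdot W\Big|=\Big|\sum_z\mathbb E\int G_{n,z}\cdot(W-W^z)\Big|\lesssim(2^n\varepsilon)^\nu.
$$

The claim follows from Lemma 2.2(ii). ∎

### 4.2 Identification of the transport term

*Proof of Lemma 4.3.* Write $\Theta_\varepsilon(t)=\bar Y^{t\varepsilon}$ for $0<t\le1/\varepsilon$. We have the bounds

$$
\begin{aligned}
\|\Theta_\varepsilon(t)\|&\lesssim t^{-\theta}&&\text{for }t\ge2,\\
\|\Theta_\varepsilon(t)-\Theta_\varepsilon(t')\|&\lesssim\log(t'/t)&&\text{for }t\le t',\\
\|\Theta_\varepsilon(t)-\Theta_\varepsilon(t')\|&\lesssim(t')^\theta&&\text{for }t\le t'\le1,\text{ in cases (F) and (G).}
\end{aligned} \tag{4.3}
$$

The first and third follow by summing Lemma 4.2 over blocks. The second follows from (3.1) and $\|k_{\ell,\ell'}\|_{L^2}\lesssim\log(\ell'/\ell)$.

Fix $0<t<t'<\infty$ and let $G=k_{t,t'}*V$. By (1.5) and scaling,

$$
\zeta_\varepsilon^{t\varepsilon}-\zeta_\varepsilon^{t'\varepsilon}=\nabla\cdot G_\varepsilon,\qquad G_\varepsilon=G(\cdot/\varepsilon,\omega^N).
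$$

To compute expectations, we may build all the media from the same $\omega$. Then $(a_\varepsilon,G_\varepsilon)$ agrees with $(a,G)(\cdot/\varepsilon,\omega)$ on the unit square, outside a boundary layer of width $O(\varepsilon)$. The integral of $|G_\varepsilon|^2$ over this layer has expectation $O(\varepsilon)$. By the ergodic theorem, every subsequence therefore has a further subsequence along which $G_\varepsilon$ is almost surely bounded in $L^2$.

By Lemma B.1, the Fourier coefficients of $Q_\varepsilon(\nabla\cdot G_\varepsilon,\cdot)$ converge in probability to those of $\gamma(t,t')\cdot\nabla R_{\bar a}$. They are bounded in $L^2(\Omega)$, so their expectations converge too. Lemma 2.2(i) gives

$$
\Theta_\varepsilon(t)-\Theta_\varepsilon(t')\to\gamma(t,t')\cdot\nabla R_{\bar a}\qquad\text{in }\mathcal Y.
$$

Testing on the modes $e_k$ with $|k|=1$ shows that $\|\gamma\cdot\nabla R_{\bar a}\|$ is comparable to $|\gamma|$. Hence (4.3) yields

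$$
|\gamma(t,t')|\lesssim t^{-\theta}\quad\text{for }t\ge2,\qquad|\gamma(t,t')|\lesssim(t')^\theta\quad\text{for }t'\le1\text{ in cases (F) and (G)}. \tag{4.4}
$$

Since $\gamma(t,t'')=\gamma(t,t')+\gamma(t',t'')$, the limits defining $\gamma(\tau)$ exist.

Letting $t'\to\infty$ and using the first bound in (4.3), we find $\Theta_\varepsilon(t)\to\gamma(t)\cdot\nabla R_{\bar a}$ for fixed $t$. The three bounds in (4.3) extend this to $t=\delta/\varepsilon\to\tau$ in the cases $\tau=\infty$, $0<\tau<\infty$ and $\tau=0$, respectively. ∎

### 4.3 Removing the regularisation at fixed $\varepsilon$

*Proof of Lemma 4.4.* In case (F), we use $\|k_{\delta,\delta'}\|_{L^1}\lesssim\delta'$. In $L^4(\Omega,W^{-1,p})$, the norm of $\zeta^\delta-\zeta^{\delta'}$ is then $O(\delta'/\varepsilon)$, and that of $\zeta^\delta$ is $O(1/\varepsilon)$. The claim follows from $\|R_a\|_*+\|Q\|_*\lesssim1$. This argument also covers $\delta=0$, with $\zeta^0=\zeta$.

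In case (G), decompose $\xi^{\delta'}$ and $\xi^\delta-\xi^{\delta'}$ into blocks. The blocks of the second function have levels $n$ with $2^{-n}\le\delta'\le\varepsilon$. For such $n$, Lemma 4.5 shows that $\|X_n\|$ and $\|Y_n\|$ are $O(\varepsilon^{-1}2^{-\theta n})$ in $L^2(\Omega)$. For $m\le n$, we claim that

$$
\mathbb E\big\|Q(\eta_n,\eta_m)-c_{nm}[a_\varepsilon]\big\|\lesssim\varepsilon^{-1}\min\big(2^{-\theta m},2^{-\theta n}2^m\big).
$$

The first bound follows from Lemma 4.5 if $2^m\varepsilon\ge1$, and from the trivial bound $O(1)$ otherwise. For the second, use $\|Q(\eta_n,\eta_m)\|\le\|Y_n\|\,\|\eta_m\|_{\mathcal W}$ and (3.2). The term $c_{nm}[a_\varepsilon]$ is bounded in the same way, by (3.4).

Now apply (3.6) and sum over the blocks. This proves the lemma with $c_\delta[a_\varepsilon,b(a_\varepsilon)]$ in place of $c_{\varepsilon,\delta}$.

By Sobolev embedding, $\mathbb E\|a_\varepsilon\|_{C^2}^2\lesssim1+\mathbb E\|h_\varepsilon\|_{H^4}^4\lesssim\varepsilon^{-16}$. Lemma C.1 therefore gives

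$$
\mathbb E\big\|Q(\xi^\delta,\xi^\delta)-Q(\xi^{\delta'},\xi^{\delta'})-\log(\delta'/\delta)\,\mathfrak c(a_\varepsilon)\big\|\lesssim\varepsilon^{-16}(\delta')^\theta.
$$

Taking the expectation and the spatial integral of the expression inside the norm, we obtain

$$
C_{\varepsilon,\delta}-C_{\varepsilon,\delta'}=\log(\delta'/\delta)\,\mathbb E\mathfrak c(a_\varepsilon)+O\big(\varepsilon^{-16}(\delta')^\theta\big).
$$

By (1.7), this means that

$$
c_{\varepsilon,\delta}-c_{\varepsilon,\delta'}=\log(\delta'/\delta)\,\mathfrak c(a_\varepsilon)+O\big(\varepsilon^{-16}(\delta')^\theta\big). \tag{4.5}
$$

The required bound on the $Z$-component follows. ∎

## 5 Proof of Proposition 1.4: Non-commutation

*Proof of (i).* Suppose that the two solutions agree on some interval $[0,T]$, and that their counterterms differ by constants. The two models have the same $a$, $Q$ and $X$. The solutions therefore have the same $v$ and $w=\mathcal L_{\bar a}v$, and the two nonlinearities (2.5) agree for $t>0$.

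Multiply the difference of the nonlinearities by $J$. Using $\nabla u=g\nabla X+J\nabla v$, we get

$$
\nabla\cdot\Psi_\gamma(u)=F(u)\qquad\text{in }\mathcal Z,
$$

where $F$ is a linear combination of the functions $gg_\mu$. The chain rule used here extends from smooth $(X,v)$ to $\mathcal X^2$ by (2.2) and density.

Letting $t\to0$ gives $\nabla\cdot\Psi_\gamma(u_0)=F(u_0)$. Therefore

$$
\int F(u_0)^2=\int F(u_0)\,\Psi_\gamma'(u_0)\cdot\nabla u_0=0,
$$

since the last integrand is a divergence. Thus $\nabla\cdot\Psi_\gamma(u_0)=0$, a contradiction. ∎

*Proof of (ii).* For $t\le1/2$, the ellipticity and Lipschitz constants of $A$ are uniform in $t$. So are the constants in (4.4). Hence $\gamma(0)=\gamma(1/L,L)+O(L^{-\theta})$ for $L\ge2$.

Let $h=\sigma*V$ and $\nabla\chi=\nabla\chi[k_{1/L,L}*V]$. The columns of $aP$ are stationary and divergence free, so $\langle P^{\mathsf T}a^{\mathsf T}\nabla\chi\rangle=0$. We subtract this identity from (1.6), using $b^0=a_s$ and $b^{11}+b^{22}=\mathrm{Id}$. This gives

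$$
\gamma^0(1/L,L)=\tfrac t2\big\langle\sin(h)\,P^{\mathsf T}(B-B^{\mathsf T})\nabla\chi\big\rangle,\qquad
(\gamma^{11}+\gamma^{22})(1/L,L)=-t\big\langle\sin(h)\,P^{\mathsf T}B^{\mathsf T}\nabla\chi\big\rangle.
$$

For $t=0$, the field $\nabla\chi$ equals

$$
\nabla\chi_0=\mathcal G*(\rho^{1/L}-\rho^L)*V,\qquad\mathcal G(x)=-\frac x{2\pi|x|^2}.
$$

The energy estimate for the cell problem gives

$$
\langle|\nabla\chi|^2\rangle^{1/2}\lesssim\log L,\qquad\langle|\nabla\chi-\nabla\chi_0|^2\rangle^{1/2}\lesssim t\log L,\qquad\langle|P-\mathrm{Id}|^2\rangle^{1/2}\lesssim t.
$$

In both formulas we may thus replace $(P,\nabla\chi)$ by $(\mathrm{Id},\nabla\chi_0)$, at a cost $O(t^2\log L)$. Gaussian integration by parts yields

$$
\langle\sin(h)\nabla\chi_0\rangle=\mathbb E[\cos h(0)]\int_{\mathbb R^2}\mathcal G(x)\,\big((\rho^{1/L}-\rho^L)*\sigma\big)(x)\,dx=y+O(1/L).
$$

Choosing $L=t^{-2/\theta}$ completes the proof. ∎

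## Appendix A. Meyers' estimate and semigroup bounds

*Proof of Lemma 2.1.* Let $z=\varrho^2e^{i\vartheta}$ with $\varrho\ge1$ and $|\vartheta|\le\pi/2+\vartheta_0$. With $D_\varrho u=(\varrho u,\nabla u)$, we have

$$
z-\nabla\cdot a\nabla=D_\varrho^*\operatorname{diag}(e^{i\vartheta},a)D_\varrho.
$$

Put $\beta=e^{-2i\vartheta_0\operatorname{sgn}\vartheta}$ and $\mathbf m=\beta\operatorname{diag}(e^{i\vartheta},a)$. If $\vartheta_0>0$ is small in terms of $\lambda$, the Hermitian part of $\mathbf m$ is uniformly positive. Hence $|1-s\mathbf m|\le1-s'$ for some $s,s'>0$ depending only on $\lambda$.

The operator $\Pi_\varrho=D_\varrho(\varrho^2-\Delta)^{-1}D_\varrho^*$ is an orthogonal projection on $L^2$. By Mikhlin's theorem, it is bounded on $L^4$ and $L^{4/3}$ uniformly in $\varrho$. By the Riesz–Thorin theorem, there is $p\in(2,4)$ such that its norm on $L^r$ is at most $1+s'$ for $p'\le r\le p$.

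For $U=D_\varrho u$, the equation $(z-\nabla\cdot a\nabla)u=D_\varrho^*G$ is equivalent to

$$
U=\Pi_\varrho(1-s\mathbf m)U+s\beta\,\Pi_\varrho G.
$$

A Neumann series gives $\|U\|_r\lesssim\|G\|_r$. For $z=1$, this is (i).

For general $z$, it follows that $(z-\nabla\cdot a\nabla)^{-1}$ is uniformly bounded from $W^{-1,p}$ to $W^{1,p}$. By the equation, its norm on $W^{-1,p}$ is then $O(1/|z|)$. This gives the analytic semigroup, with $\|\mathcal L_a^jK_t\|_{W^{-1,p}\to W^{-1,p}}\lesssim t^{-j}$.

Since $\mathcal L_a\colon W^{1,p}\to W^{-1,p}$ is an isomorphism that commutes with $K_t$, the bounds in (ii) follow for $s,s'\in\{-1,1\}$. Real interpolation gives the remaining cases. ∎

## Appendix B. Qualitative homogenisation

We use the classical homogenisation and corrector theorems [JKO, Chapters 5 and 7], [MT] in the following form. For a stationary ergodic elliptic field $a$, almost surely the following holds on every bounded open set. Suppose that $y_\varepsilon\rightharpoonup y$ in $H^1$ and that $\nabla\cdot a(\cdot/\varepsilon)\nabla y_\varepsilon$ converges in $H^{-1}$. Then $a(\cdot/\varepsilon)\nabla y_\varepsilon\rightharpoonup\bar a\nabla y$ in $L^2$. If $y$ is smooth, then also $\nabla y_\varepsilon-P(\cdot/\varepsilon)\nabla y\to0$ in $L^2_{\mathrm{loc}}$.

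**Lemma B.1.** *Let $(a,G)$ be jointly stationary and ergodic, with $a$ elliptic and $\langle|G|^2\rangle<\infty$. Let $(a_\varepsilon,G_\varepsilon)$ be fields on $\mathbb T^2$, with $a_\varepsilon$ elliptic. Assume that on each compact subset of $(0,1)^2$ they agree with $(a,G)(\cdot/\varepsilon)$ for small $\varepsilon$. Let $Q_\varepsilon$ and $\bar Q$ be the forms of $(a_\varepsilon,b(a_\varepsilon))$ and $(\bar a,\bar b)$.*

*Then almost surely, for all smooth $w,w'$ and in the sense of distributions,*

$$
R_{a_\varepsilon}w\to R_{\bar a}w,\qquad Q_\varepsilon(w,w')\to\bar Q(w,w').
$$

*Along any sequence on which $G_\varepsilon$ is bounded in $L^2$, one also has*

$$
Q_\varepsilon^\mu(\nabla\cdot G_\varepsilon,w)\to\big\langle P^{\mathsf T}b^\mu(a)\nabla\chi[G]\big\rangle\cdot\nabla R_{\bar a}w.
$$

*Proof.* For a sequence bounded in $L^r(\mathbb T^2)$ with $r>1$, weak convergence on compact subsets of $(0,1)^2$ implies weak convergence on $\mathbb T^2$. We use this repeatedly.

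Let $y$ be a weak $H^1$ limit point of $R_{a_\varepsilon}w$. The fluxes converge weakly to $\bar a\nabla y$, so $y=R_{\bar a}w$. This function is smooth, and hence

$$
\nabla R_{a_\varepsilon}w-P(\cdot/\varepsilon)\nabla R_{\bar a}w\to0\qquad\text{in }L^2_{\mathrm{loc}}((0,1)^2). \tag{B.1}
$$

Next, let $y_\varepsilon=R_{a_\varepsilon}\nabla\cdot G_\varepsilon$, and let $y$ be a weak $H^1$ limit point. Let $\chi_\varepsilon$ be the mean zero function on $(0,1)^2$ with gradient $\nabla\chi[G](\cdot/\varepsilon)$. By the ergodic theorem, $\chi_\varepsilon\rightharpoonup0$ in $H^1$. Locally in the square,

$$
\nabla\cdot a_\varepsilon\nabla(y_\varepsilon-\chi_\varepsilon)=y_\varepsilon.
$$

Thus $a_\varepsilon\nabla y_\varepsilon+G_\varepsilon\rightharpoonup\bar a\nabla y+\langle a\nabla\chi[G]+G\rangle$ on $\mathbb T^2$. The last term is constant, so $\mathcal L_{\bar a}y=0$ and $y=0$. The corrector theorem, applied to $y_\varepsilon-\chi_\varepsilon$, now gives

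$$
\nabla y_\varepsilon-\nabla\chi[G](\cdot/\varepsilon)\to0\qquad\text{in }L^2_{\mathrm{loc}}((0,1)^2). \tag{B.2}
$$

The claims about $Q_\varepsilon$ follow locally from (B.1), (B.2) and the ergodic theorem. By Lemma 2.1, the products are bounded in $L^r$ with $1/r=1/2+1/p<1$. They therefore converge on $\mathbb T^2$. ∎

## Appendix C. Freezing of coefficients

The following is a Fourier version of the freezing argument in [Sin].

**Lemma C.1.** *Let $a\in C^2(\mathbb T^2)$ be elliptic and $b=b(a)$. For $0<\delta\le\delta'\le1$,*

$$
\big\|c_\delta[a,b]-c_{\delta'}[a,b]-\log(\delta'/\delta)\,\mathfrak c(a)\big\|_{p/2}\lesssim\delta'\,\|a\|_{C^2}^2.
$$

*Proof.* For $k\ne0$, put $m_k(x)=(4\pi^2\,k\cdot a(x)k)^{-1}$. Then

$$
\mathcal L_a(m_ke_k)-e_k=\big(m_k-2\pi i\,\nabla\cdot(m_kak)\big)e_k-\nabla\cdot(e_k\,a\nabla m_k).
$$

Since $\|\varphi e_k\|_{W^{-1,p}}\lesssim|k|^{-1}\|\varphi\|_{C^1}$, the right-hand side is $O(\|a\|_{C^2}^2|k|^{-2})$ in $W^{-1,p}$. Lemma 2.1 gives

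$$
\|\nabla R_ae_k-2\pi ik\,m_ke_k\|_p\lesssim\|a\|_{C^2}^2|k|^{-2},\qquad\|\nabla R_ae_k\|_p\lesssim|k|^{-1}.
$$

Therefore, in $L^{p/2}$,

$$
Q(e_k,e_{-k})=\frac{k\cdot bk}{4\pi^2(k\cdot ak)^2}+O\big(\|a\|_{C^2}^2|k|^{-3}\big).
$$

We have

$$
c_\delta[a,b]-c_{\delta'}[a,b]=\sum_{k\ne0}\phi(k)\,Q(e_k,e_{-k}),\qquad\phi(k)=\hat\rho(\delta k)^2-\hat\rho(\delta'k)^2.
$$

As $\rho$ is even, $|\phi(k)|+|k||\nabla\phi(k)|\lesssim1\wedge|\delta'k|^2$. Moreover, $\sum_{k\ne0}(1\wedge|\delta'k|^2)|k|^{-3}\lesssim\delta'$. This bounds the contribution of the error terms. It also bounds the error made in replacing the sum of the main terms by an integral over $\mathbb R^2$.

We evaluate that integral in polar coordinates. For a unit vector $e$, Frullani's formula gives $\int_0^\infty\phi(re)\,dr/r=\log(\delta'/\delta)$. Differentiating the identity $\int_{S^1}(e\cdot a_se)^{-1}de=2\pi(\det a_s)^{-1/2}$ with respect to $a_s$ gives

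$$
\int_{S^1}\frac{e\cdot be}{4\pi^2(e\cdot ae)^2}\,de=\frac{\operatorname{tr}(b\,a_s^{-1})}{4\pi\sqrt{\det a_s}}=\mathfrak c(a).\qquad∎
$$
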